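# Chromatic Smith theory for finite-dimensional complexes and compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The chromatic Smith theorem says that if an abelian $p$-group of rank $r$ acts on a finite $K(n+r)$-acyclic complex, then the fixed set is $K(n)$-acyclic. We extend it, as an inequality of dimensions, to actions of compact Lie groups on finite-dimensional complexes that may have infinitely many cells. We also construct fixed-point-free actions showing that the resulting fixed point theorem is sharp. This answers two questions of Balderrama and Kuhn. Finally, we reduce the optimal loss of height for a compact Lie group to that for finite groups. Combined with the recent solution of the finite case, this determines the Balmer spectrum of finite $G$-spectra for every compact Lie group at every prime.

## 1. Introduction

Fix a prime $p$. Let $K(n)$ be Morava $K$-theory, with $K(0)=H\mathbb Q$ and $K(\infty)=H\mathbb F_p$. A space is *$K(n)$-acyclic* if its map to a point is a $K(n)_*$-isomorphism; in particular it is nonempty. Homology and cohomology of based spaces are reduced. Heights are finite unless stated otherwise.

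Throughout, $G$ is a compact Lie group with identity component $G_0$, and subgroups are closed. A *finite-dimensional $G$-complex* is a finite-dimensional $G$-CW complex with finitely many orbit types. It may have infinitely many cells.

We attach two numbers to a subgroup $H\le G$. Each is $\infty$ if the set being minimized over is empty.

* $r_n(G,H)$ is the least $r\ge0$ such that, for every finite based $G$-CW complex $X$, if $X^H$ is $K(n+r)$-acyclic then $X^G$ is $K(n)$-acyclic.
* $\ell(G,H)$ is the least number of finite quotients in a chain $H=H_0\lhd H_1\lhd\dots\lhd H_s=G$ in which each $H_i/H_{i-1}$ is a circle or a finite cyclic $p$-group.

For an abelian $p$-group $A$, the number $\ell(A,1)$ is the rank of $A$.

### Previous results

**Finite groups and finite complexes.** Balmer and Sanders [BS1] proved $r_n(C_p,1)=1$. Barthel, Hausmann, Naumann, Nikolaus, Noel and Stapleton [6A] proved $r_n=\ell$ for abelian $p$-groups. The upper bound is the chromatic Smith theorem, which has short proofs by Kuhn [Ku] and Balderrama–Kuhn [BK]. Kuhn and Lloyd [KL] upgraded it to an inequality of dimensions for finite complexes, and asked whether $r_n=\ell$ for all finite $p$-groups. Two 2026 preprints, by OpenAI [OA] and by Burklund, Hausmann, Levy and Meier [BHLM, Theorem 1.3], answer this affirmatively. We use the following special case, and only in Theorem D:

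> **(F)** For every finite $p$-group $W$ and every $n\geq 0$, one has $r_n(W,1)=\ell(W,1)$.

**Compact Lie groups.** Barthel, Greenlees and Hausmann [BGH] determined the Balmer spectrum, and hence $r_n$, for abelian compact Lie groups. For a general $G$ they did so away from a finite set of primes, which for $O(2)$ contains $p=2$.

**Infinite complexes.** Smith's classical theorem needs only finite dimension. Balderrama and Kuhn [BK, Theorem 1.3] showed that an abelian $p$-group of rank $r$ acting on a finite-dimensional $K(r)$-acyclic complex has a fixed point. They asked two questions [BK, §4.3].

1. Does the chromatic Smith theorem hold for finite-dimensional complexes when $n\ge1$? For trivial actions this is a theorem of Bousfield [Bo]. For $n=0$ they note that it fails for a rational circle with trivial action.
2. Can $C_p^r$ act without fixed points on a finite-dimensional $K(r-1)$-acyclic complex? They record examples of Goodwillie and Leary for $r=1$.

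### New results

For a based space $Y$, define elements of $\mathbb N\cup\{\infty\}$ by
$$k_n(Y)=\dim_{K(n)_*}K(n)_*(Y)\quad(n\ge1),\qquad k_0(Y)=\sum_i\dim_{\mathbb Q_p}H^i(Y;\mathbb Z_p)[1/p].$$
For a finite complex, $k_0(Y)=\dim K(0)_*(Y)$.

**Theorem A.** *Let $G$ be a compact Lie group, $H\le G$, and $X$ a based finite-dimensional $G$-complex. If $n\ge0$ and $m\ge n+\ell(G,H)$, then*
$$k_n(X^G)\le k_m(X^H).$$
*If $G=C$ is a cyclic $p$-group, then the dimension of the invariants already gives a bound:*
$$k_n(X^C)\le\dim_{K(n+1)_*}\big(K(n+1)_*(X)\big)^C.$$
*In particular, let $n\ge1$ and $m\ge n+\ell(G,H)$, and let $X$ be any finite-dimensional $G$-complex, not necessarily based. If $X^H$ is $K(m)$-acyclic, then $X^G$ is $K(n)$-acyclic.*

This answers Question 1 and supplies a valid replacement at $n=0$. The main theorem of [Ku] is the case where $G$ is an abelian $p$-group, $H=1$, $X$ is finite, and the right side is zero.

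**Theorem B.** *Let $G$ be finite, $H\le G$, and $m\ge0$.*

1. *If $m\ge\ell(G,H)$, every finite-dimensional $G$-complex $X$ with $X^H$ $K(m)$-acyclic has a $G$-fixed point.*
2. *If $m<r_0(G,H)$, there is a finite-dimensional $G$-complex $X$ with $X^H$ $K(m)$-acyclic and $X^G=\emptyset$.*

By [6A], it follows that an abelian $p$-group of rank $r$ can act without fixed points on a finite-dimensional $K(m)$-acyclic complex if and only if $m<r$. This answers Question 2.

**Theorem C.** *Let $G$ be a compact Lie group, and let $\bar H$ be the image of $H\le G$ in $\pi_0G$. If $G_0$ normalizes $H$ and $HG_0/H$ is a torus (possibly trivial), then*
$$r_n(G,H)=r_n(\pi_0G,\bar H),\qquad \ell(G,H)=\ell(\pi_0G,\bar H).$$
*Otherwise $r_n(G,H)=\ell(G,H)=\infty$.*

For example, let $p=2$ and let $H\le O(2)$ be generated by a reflection. Classical Smith theory, applied to large dihedral $2$-groups, shows that a finite $O(2)$-complex with $X^H$ mod $2$ acyclic has $X^{O(2)}$ mod $2$ acyclic. Theorem C shows that no finite height suffices: for every $m$ there is a finite $O(2)$-complex with $X^H$ $K(m)$-acyclic and $X^{O(2)}$ not even rationally acyclic.

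Theorems A–C do not depend on (F). With (F), we find that the range of heights in Theorem A is optimal for every pair, and that the two cases of Theorem B are exhaustive.

To state this, let $P_G(H,m)$, for $0\le m\le\infty$, be the prime ideal of compact $p$-local $G$-spectra $x$ with $K(m)_*\Phi^Hx=0$. Our index is one less than that of [BS1, BGH]. The *type function* of $x$ is $H\mapsto\operatorname{type}(\Phi^Hx)$. The set $\operatorname{Sub}(G)$ of subgroups carries the Hausdorff metric topology.

**Theorem D.** *Let $G$ be a compact Lie group.*

1. *For $m<\infty$, one has $P_G(H,m)\subseteq P_G(K,n)$ if and only if some conjugate $H'$ of $H$ lies in $K$ and satisfies $m\ge n+\ell(K,H')$. In particular, $r_n(G,H)=\ell(G,H)$.*
2. *A conjugation-invariant function $f\colon\operatorname{Sub}(G)\to\mathbb N\cup\{\infty\}$ is the type function of a compact $p$-local $G$-spectrum if and only if it is locally constant and, for all $H\lhd K\le G$,*
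$$f(H)\le f(K)+1\ \text{ if $K/H$ is a cyclic $p$-group},\qquad f(H)\le f(K)\ \text{ if $K/H$ is a circle}.$$

The $P_G(H,m)$ are all the primes [BGH, Theorem 1.1], and supports of compact objects form a basis of closed sets. So part 2 determines the Balmer spectrum.

## 2. A nonequivariant comparison

Fix $n\ge0$. Let $E$ be the Morava $E$-theory of the Honda formal group of height $n+1$ over $\mathbb F_p$; for $n=0$ take $E=KU_p$. It is an $E_\infty$-ring with
$$E_*=\mathbb Z_p[[u_1,\dots,u_n]][u^{\pm1}],\qquad |u|=2.$$
Put $u_0=p$ and $t=u_n$. Define
$$R=E/u_0\wedge_E\dots\wedge_EE/u_{n-1},\qquad \bar R=R/t,\qquad O=\pi_0R,$$
with $R=E$ when $n=0$. Thus $O$ is $\mathbb F_p[[t]]$ or $\mathbb Z_p$, a discrete valuation ring with uniformizer $t$. Comparing adjacent heights through such a theory goes back to Ravenel [Ra, Theorem 2.11].

Let $\mathbb T$ be the circle group. We choose the parameters and a coordinate $x\in E^0(B\mathbb T)$ in the standard way, so that
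$$[p](x)=x^{p^n}\psi(x)\ \text{ in }O[[x]],\qquad \psi(0)=t,\qquad \psi\not\equiv0\pmod t.\tag{2.1}$$

For an $E$-module $M$, write $\pi M=\pi_0M\oplus\pi_1M$. We write $F(-,-)$ for function spectra.

Call a homotopy associative ring spectrum a *field* if its coefficients form a graded field. The quotients above have associative products [St, Proposition 3.1], so $\bar R$ and $R[1/t]$ are fields. Every $p$-local field is a wedge of suspensions of some $K(j)$ [HS, Proposition 1.8]. Here $j$ is the height of the formal group, which is $n+1$ for $\bar R$ and $n$ for $R[1/t]$. In particular $K(n)\wedge R[1/t]\ne0$. Since $\bar R_*=\mathbb F_p[u^{\pm1}]$, we also have
$$\dim_{\mathbb F_p}\pi F(Y,\bar R)=k_{n+1}(Y)\tag{2.2}$$
for every based space $Y$.

**Lemma 2.1.** *Let $A$ and $B$ be fields with $A\wedge B\neq0$. A map of finite spectra has the same rank in $A$-homology and in $B$-homology. The same holds in cohomology.*

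*Proof.* There is a natural isomorphism $(B\wedge A)_*Z\cong\pi_*(B\wedge A)\otimes_{A_*}A_*Z$, and the first factor is nonzero and free. So a map vanishes in $A$-homology exactly when it vanishes in $(B\wedge A)$-homology. By symmetry, this happens exactly when it vanishes in $B$-homology.

Attaching a cell raises or lowers the dimension of homology by one, according to whether the attaching map is zero or nonzero in homology. By induction, $\dim A_*Z=\dim B_*Z$ for finite $Z$. The rank of a map is determined by the dimensions for its source, target and cofibre. Spanier–Whitehead duality gives the statement in cohomology. ∎

Set
$$h(Y)=\dim_{O[1/t]}\big(\pi F(Y,R)\big)[1/t].$$
Here $t$ is inverted *after* taking cohomology, so on infinite complexes this is not the theory represented by $R[1/t]$. The next result is what allows us to pass beyond finite complexes.

**Proposition 2.2.** *If $Y$ is a finite-dimensional based CW complex, then $k_n(Y)\le h(Y)$.*

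*Proof.* First let $n\ge1$, and let $a\le k_n(Y)$ be finite. Choose $a$ independent homogeneous classes in $K(n)_*Y$. They come from a finite subcomplex $Y'$. Since $K(n)^*Y$ is dual to $K(n)_*Y$, there are $a$ homogeneous classes in $K(n)^*Y$ whose restrictions to $Y'$ are independent. Together they give a map
$$\Sigma^\infty Y\longrightarrow\tau_{\ge0}\Big(\bigvee_{i=1}^a\Sigma^{d_i}K(n)\Big).$$

The target is connective and each of its homotopy groups is finite. It therefore has a CW model with finite skeleta. Since $Y$ is finite-dimensional, the map factors through a finite spectrum $Z$.

The composite $\Sigma^\infty Y'\to\Sigma^\infty Y\to Z$ is a map of finite spectra of rank at least $a$ in $K(n)$-cohomology. By Lemma 2.1 it has rank at least $a$ in $R[1/t]$-cohomology. On finite spectra that theory agrees with $R^*(-)[1/t]$, so the induced map factors through $R^*(Y)[1/t]$. Hence $h(Y)\ge a$.

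Now let $n=0$. The Adams operation $\psi^{1+p}$ acts on the Atiyah–Hirzebruch spectral sequence for $KU_p^*(Y)$. It acts by $(1+p)^j$ on the row with coefficients $\pi_{2j}KU_p$. So every differential vanishes after inverting $p$. The filtration is finite, and thus $h(Y)=k_0(Y)$. ∎

## 3. Proof of Theorem A

We combine localization at an Euler class, as in [BK], with a rank estimate over a discrete valuation ring.

Let $\mathcal E=F(B\mathbb T_+,E)$, so that $\pi_0\mathcal E=E_0[[x]]$. For a based $\mathbb T$-space $Z$, consider the $\mathcal E$-module
$$M(Z)=F(E\mathbb T_+\wedge_{\mathbb T}Z,\,R).$$
We use three standard facts.

**(a)** The Gysin sequence gives $M(Z)/x\simeq F(Z,R)$, where $\mathcal E$ acts on the right side through $\mathcal E\to E$.

**(b)** The module $M(Z)$ is *$x$-complete*, meaning that the homotopy limit of its tower of multiplications by $x$ is zero. Indeed, $M(Z)$ is the limit of the modules $F(S^{2j-1}_+\wedge_{\mathbb T}Z,R)$, and $x^j$ acts as zero on the $j$th one. Cofibres of maps of $x$-complete modules are $x$-complete.

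**(c)** A nonzero element $a\in E_0[[x]]$ acts as zero on $\mathcal E/a$. This is because $\mathcal E/a$ has even homotopy, so its homotopy classes of module endomorphisms inject into $\pi_0(\mathcal E/a)$. Hence $a$ acts as zero on $N\wedge_{\mathcal E}\mathcal E/a$ for every module $N$. In particular, $u_0,\dots,u_{n-1}$ and $a$ all annihilate $\pi(M(Z)/a)$.

**Lemma 3.1.** *Let $N$ be an $x$-complete $\mathcal E$-module. Suppose $E_0[[x]]$ acts on $\pi N$ through a quotient $D$ that is a discrete valuation ring with uniformizer $x$. Then*
$$\operatorname{rank}_D\pi N\le\operatorname{length}\pi(N/x).$$

*Proof.* Assume that the right side is a finite number $d$. Since $\pi N/x\pi N$ embeds in $\pi(N/x)$, there is a map $g\colon D^d\to\pi N$ that is onto modulo $x$. Given $m_0\in\pi N$, write successively $m_i=g(a_i)+xm_{i+1}$.

The ring $D$ is complete, so we may put $b_i=\sum_{j\ge0}x^ja_{i+j}\in D^d$. Then
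$$m_i-g(b_i)=x\big(m_{i+1}-g(b_{i+1})\big).$$
By $x$-completeness and the Milnor sequence, the inverse limit of $\pi N$ along $x$ is zero. So $m_0=g(b_0)$, and $g$ is onto. ∎

**Proposition 3.2.** *Let $C=C_{p^k}$ with $k\ge1$, and let $X$ be a based finite-dimensional $C$-complex. Then*
$$k_n(X^C)\le\dim\big(K(n+1)_*X\big)^C.$$

*Proof.* Regard $C$ as a subgroup of $\mathbb T$.

*Step 1: a discrete valuation ring.* In $O[[x]]$, put $y=[p^{k-1}](x)$ and $f=\psi(y)$. By (2.1),
$$[p^k](x)=y^{p^n}f,\qquad f\equiv t\pmod y.$$
Thus $(f,x)=(t,x)$ is the maximal ideal of the two-dimensional regular local ring $O[[x]]$. So $D=O[[x]]/(f)$ is a discrete valuation ring with uniformizer $x$.

Since $f\not\equiv0$ modulo $t$, Weierstrass preparation shows that $D$ is free over $O$ of some finite rank $e\ge1$. Hence $t\neq0$ in $D$, and $D[1/t]$ is the fraction field of $D$. As $y$ divides $t$ in $D$, we also have $y\ne0$ in $D$.

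Lift $f$ to $\tilde f\in E_0[[x]]$ with constant term $t$, and put
$$N(X)=M(\mathbb T_+\wedge_CX)/\tilde f=F(EC_+\wedge_CX,R)/\tilde f.$$
By (c), $\pi N(X)$ is a $D$-module.

*Step 2: an upper bound for its rank.* By (a), $N(X)/x\simeq F(\mathbb T_+\wedge_CX,\bar R)$. So (b), Lemma 3.1 and (2.2) give
$$\operatorname{rank}_D\pi N(X)\le k_{n+1}(\mathbb T_+\wedge_CX).$$

Let $g$ generate $C$. The operator $g-1$ on $K(n+1)_*X$ satisfies $(g-1)^{p^k}=0$. We may assume that its kernel is finite-dimensional, and then so is $K(n+1)_*X$. The kernel and cokernel of $g-1$ therefore have equal dimension. The Wang sequence of the mapping torus $\mathbb T_+\wedge_CX$ now gives
$$\operatorname{rank}_D\pi N(X)\le2\dim\big(K(n+1)_*X\big)^C.\tag{3.1}$$

*Step 3: localization.* The space $X/X^C$ has a finite filtration whose layers are wedges of suspensions of orbits $C/C'_+$ with $C'$ proper. The class $y$ is the Euler class of a character that is trivial on every such $C'$. So $y$ annihilates the Borel $R$-cohomology of each layer, which is a product of shifts of groups $R^*(BC'_+)$. Hence a power of $y$ annihilates $\pi N(X/X^C)$. Since $y\neq0$ in $D$,
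$$\operatorname{rank}_D\pi N(X)=\operatorname{rank}_D\pi N(X^C).\tag{3.2}$$

*Step 4: the fixed set.* The ring $E^*(BC_+)=E^*[[x]]/([p^k](x))$ is finite free over $E^*$, and the Künneth map
$$F(BC_+,E)\wedge_EF(Y,E)\to F(BC_+\wedge Y,E)$$
is an equivalence for every based space $Y$ ([HKR, §5]; see [BK, Lemma 2.4]). Smashing with the finite $E$-module $R$ gives
$$\pi F(BC_+\wedge X^C,R)\cong A\otimes_O\pi F(X^C,R),\qquad A=O[[x]]/([p^k](x)).$$

Multiplication by $f$ on the finite-dimensional $O[1/t]$-vector space $A[1/t]$ has cokernel $D[1/t]$, of dimension $e$. Its kernel therefore also has dimension $e$. So $(\pi N(X^C))[1/t]$ has dimension $2e\,h(X^C)$ over $O[1/t]$. Equivalently,
$$\operatorname{rank}_D\pi N(X^C)=2h(X^C).\tag{3.3}$$

Now combine (3.1)–(3.3) with Proposition 2.2. ∎

**Proposition 3.3.** *If $X$ is a based finite-dimensional $\mathbb T$-complex, then $k_j(X^{\mathbb T})\le k_j(X)$ for all $j\ge0$.*

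*Proof.* Choose $q>0$ divisible by the orders of all finite isotropy groups of $X$.

For $j=n+1\ge1$, put $N(X)=M(X)/t$ and $D=\mathbb F_p[[x]]$. Facts (a)–(c), Lemma 3.1 and (2.2) give $\operatorname{rank}_D\pi N(X)\le k_j(X)$. The Euler class $[q](x)$ is nonzero in $D$. As in Step 3 above, a power of it annihilates $\pi N(X/X^{\mathbb T})$. So $\pi N(X)$ has the same rank as
$$\pi N(X^{\mathbb T})=\big(\pi F(X^{\mathbb T},\bar R)\big)[[x]],$$
and this rank is at least $k_j(X^{\mathbb T})$.

For $j=0$, use the nonnegatively graded $\mathbb Q_p[x]$-module $H^*(E\mathbb T_+\wedge_{\mathbb T}X;\mathbb Z_p)[1/p]$, where now $|x|=2$. The Gysin sequence and the graded Nakayama lemma bound its rank by $k_0(X)$. Inverting the Euler class $qx$ shows that its rank equals $k_0(X^{\mathbb T})$. ∎

*Proof of Theorem A.* Applying Proposition 3.2 to a trivial action gives $k_j(Y)\le k_{j+1}(Y)$ for every finite-dimensional $Y$. The statement for cyclic groups is Proposition 3.2.

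Choose a chain $H=H_0\lhd\dots\lhd H_s=G$ realizing $\ell(G,H)$. The $H_i/H_{i-1}$-space $X^{H_{i-1}}$ is built from pieces $(G/J)^{H_{i-1}}\times D^d$, with $d$ bounded and finitely many $J$. Each $(G/J)^{H_{i-1}}$ is a compact smooth $H_i/H_{i-1}$-manifold, so it has a finite equivariant CW structure [Il]. By cellular approximation, $X^{H_{i-1}}$ is equivalent to a finite-dimensional $H_i/H_{i-1}$-complex. Its fixed set is $X^{H_i}$.

Apply Proposition 3.2 at each finite step and Proposition 3.3 at each circle step. This gives
$$k_n(X^G)\le k_{n+\ell(G,H)}(X^H)\le k_m(X^H).$$

For the last assertion, apply this inequality to the unreduced suspension of $X$, based at a cone point. The unreduced suspension of $\emptyset$ is $S^0$, so the conclusion includes $X^G\ne\emptyset$. ∎

## 4. Proof of Theorem B

For part 1 with $m\ge1$, apply Theorem A with $n=0$ to the unreduced suspension of $X$, and use $k_0(S^0)=1$. If $m=0$, then $H=G$ and there is nothing to prove.

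For part 2 we work with integral genuine $G$-spectra, with unit $\mathbb S$. Put $\kappa=K(m)_*\Phi^H$. By hypothesis there is a finite $G$-spectrum $z$ with $\kappa(z)=0$ and $\Phi^Gz$ rationally nontrivial. In particular $H\neq G$.

Let $V$ be the reduced real regular representation of $G$. For $B\le G$, put
$$v_B=\dim V^B=[G:B]-1.$$

**Lemma 4.1.** *There is a $\kappa$-isomorphism $Y\to\mathbb S$, a finite filtration $0=Y_0\to\dots\to Y_q=Y$, and an integer $b\ge0$ with the following property. Each $Y_i/Y_{i-1}$ is a wedge of spectra $\Sigma^dG/B_+$ with $B\neq G$ and $|d|\le b$.*

*Proof.* Let $\xi\colon I\to\mathbb S$ be the fibre of the unit $\mathbb S\to z\wedge Dz$, where $Dz$ is the dual of $z$. Then $\kappa(\xi)$ is an isomorphism.

The finite spectrum $\Phi^Gz$ has type $0$ at every prime. So $\Phi^G\xi$ vanishes in every Morava $K$-theory at every prime, including heights $0$ and $\infty$. By the nilpotence theorem [HS, Theorem 3], it is smash nilpotent at each prime. It is also a torsion class, so it is null at all but finitely many primes. Thus some smash power $\varphi\colon J\to\mathbb S$ of $\xi$ is a $\kappa$-isomorphism with $\Phi^G\varphi\simeq0$.

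Since $[J,S^{\infty V}]^G=[\Phi^GJ,\mathbb S]$ and $J$ is finite, the composite $J\to\mathbb S\to S^{aV}$ is null for some $a$. So $\varphi$ factors as
$$J\xrightarrow{\ s\ }A\xrightarrow{\ \varepsilon\ }\mathbb S,\qquad A=\Sigma^\infty S(aV)_+.$$

Consider the two maps $\alpha=\varphi\wedge1$ and $\beta=s\wedge\varepsilon$ from $J\wedge A$ to $A$. They satisfy $\varepsilon\alpha\simeq\varepsilon\beta$, and $\kappa(\alpha)$ is an isomorphism. Moreover,
$$e=\kappa(\beta)\kappa(\alpha)^{-1}=\kappa(s)\kappa(\varphi)^{-1}\kappa(\varepsilon)$$
is an idempotent, and $\kappa(\varepsilon)$ maps its image isomorphically onto $\kappa(\mathbb S)$.

Let $Y$ be the cofibre of the map
$$\bigvee_{i\ge0}J\wedge A\longrightarrow\bigvee_{i\ge0}A$$
that sends summand $i$ by $\alpha$ to summand $i$ and by $-\beta$ to summand $i+1$. The maps $\varepsilon$ extend to a map $Y\to\mathbb S$. The group $\kappa(Y)$ is the colimit of $\kappa(A)$ along $e$, so this map is a $\kappa$-isomorphism.

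Both $A$ and $J\wedge A$ are built from finitely many cells with proper isotropy. Their cell filtrations give the required filtration of $Y$. ∎

Let $\Gamma_i$ be the cofibre of $Y_i\to\mathbb S$. Then $\Gamma_0=\mathbb S$ and $\kappa(\Gamma_q)=0$, and there are cofibre sequences
$$Y_i/Y_{i-1}\to\Gamma_{i-1}\to\Gamma_i.\tag{4.1}$$

We now realize a twist of these sequences by spaces. For an unbased $G$-space $X$, let $\bar X$ be the fibre of $\Sigma^\infty X_+\to\mathbb S$. A $B$-fixed base point identifies the restriction of $\bar X$ to $B$ with $\Sigma^\infty X$.

Put $k=3b+3$. We construct finite-dimensional $G$-complexes $X_0\subseteq\dots\subseteq X_q$ such that:

* $X_i^G=\emptyset$;
* $\bar X_i\simeq S^{kV-1}\wedge\Gamma_i$;
* for each proper subgroup $L$, the space $X_i^L$ is $c_L$-connected, where $c_L=kv_L-b-2$.

Start with the unit sphere $X_0=S(kV)$. Suppose $X_{i-1}$ has been constructed, and consider a summand $\Sigma^dG/B_+$ of $Y_i/Y_{i-1}$. After smashing (4.1) with $S^{kV-1}$, this summand gives a stable $B$-map
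$$S^U\to\Sigma^\infty X_{i-1},\qquad U=kV+d-1.$$
Since $v_B\ge1$, the virtual representation $U$ is an actual representation of $B$, and we can choose a base point in $S(kV)^B$.

By the equivariant Freudenthal theorem [Ma, IX.1.4], this stable map comes from a based $B$-map $S^U\to X_{i-1}$, provided that
$$\dim U^L\le2c_L\quad\text{and}\quad\dim U^L\le c_{L'}\qquad\text{for all }L\le B\text{ and }L'\subsetneq L.$$
These inequalities follow from $\dim U^L\le kv_L+b-1$, from $v_L\ge1$ and $v_{L'}\ge v_L+1$, and from the choice of $k$.

For each summand, attach $G\times_BD(U\oplus\mathbb R)$ to $X_{i-1}$ along a cellular representative of the resulting map $G\times_BS^U\to X_{i-1}$. Call the result $X_i$. It is finite-dimensional and has no $G$-fixed points. The spectrum $\bar X_i$ is the cofibre of the prescribed map $\bigvee G_+\wedge_BS^U\to\bar X_{i-1}$, so it is $S^{kV-1}\wedge\Gamma_i$. On $L$-fixed points we have attached only cells of dimension at least $kv_L-b$, so the connectivity condition persists.

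Finally, $\kappa(\bar X_q)=0$ says exactly that $X_q^H$ is $K(m)$-acyclic. Take $X=X_q$. ∎

## 5. Proofs of Theorems C and D

### Standard facts

In this section $G$-spectra are genuine and $p$-local. Write $\kappa_{L,j}=K(j)_*\Phi^L$ for $0\le j\le\infty$. These functors satisfy the Künneth formula. We use the following facts.

**(S1)** The functors $\Phi^L$ are jointly conservative. A ring $G$-spectrum on which all $\kappa_{L,j}$ vanish is zero [BGH, §§2.2, 3.2].

**(S2)** A thick ideal $P$ of compact $G$-spectra has a finite localization $\mathbb S\to\Lambda$. Here $\Lambda$ is an idempotent commutative ring, $x\wedge\Lambda=0$ for $x\in P$, and the fibre of $\mathbb S\to\Lambda$ lies in the localizing subcategory generated by $P$. For each compact $\Lambda$-module $c$, there is a compact $G$-spectrum $x$ with $c\vee\Sigma c\simeq x\wedge\Lambda$. See [HPS, Theorem 3.3.3] and [Ne, Theorem 2.1].

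**(S3)** For compact $x$, the spectrum $x\vee\Sigma x$ is the $p$-localization of $S^{-U}\wedge\Sigma^\infty X$ for some representation $U$ and some finite based $G$-CW complex $X$. Indeed, such objects form a triangulated subcategory, and every compact object is a retract of one [BGH, §2.2]. So inclusions between primes can be tested on finite based complexes. In particular, $r_n(G,H)$ is the least $r$ with $P_G(H,n+r)\subseteq P_G(G,n)$.

**(S4)** Suppose $P_G(H,m)\subseteq P_G(K,n)$. Testing on $G/K_+$ shows that $H$ is subconjugate to $K$. Testing on finite spectra of each type [Mi], with trivial action, shows that $m\ge n$.

A compact Lie group is *$p$-toral* if its identity component is a torus and its component group is a $p$-group.

### Factoring an inclusion of primes

Steps 1 and 2 below adapt the Tate intermediate value theorem of Balmer and Sanders [BS2]. We include the argument in the form we need.

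**Proposition 5.1.** *Let $0\le m,n\le\infty$. Suppose $P_G(H,m)\subseteq P_G(K,n)$ and $H$ is not conjugate to $K$. Then there are a subgroup $L$ with $H\lhd L$ and a height $0\le j\le\infty$ such that $L/H$ is nontrivial and $p$-toral, and*
$$P_{L/H}(1,m)\subseteq P_{L/H}(L/H,j),\qquad P_G(L,j)\subseteq P_G(K,n).$$

*Proof.* Write $P\subseteq Q$ for the two given primes, and let $\Lambda$ be as in (S2). Both $\kappa_{H,m}$ and $\kappa_{K,n}$ vanish on $P$, so both are nonzero on $\Lambda$. If $J\subsetneq H$, then $G/J_+\in P$, so
$$\operatorname{res}_J\Lambda=0\qquad(J\subsetneq H).\tag{5.1}$$
Let $\mathcal F$ be the family of subgroups subconjugate to $H$. Mutually subconjugate subgroups of a compact Lie group are conjugate, so (S4) gives $K\notin\mathcal F$.

*Step 1: a pullback square.* Put $N=N_G(H)$ and $W=N/H$. Define ring $G$-spectra
$$B=F\big((G\times_NEW)_+,\Lambda\big),\qquad\Theta=\widetilde E\mathcal F\wedge B.$$

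Let $Z$ be the cofibre of $(G\times_NEW)_+\to S^0$. Since $(G\times_NEW)^H=EW$ is contractible, $\Phi^HZ=0$. Together with (5.1), this gives $\operatorname{res}_H(Z\wedge\Lambda)=0$. Hence $F(Z,\Lambda)\simeq F_\Lambda(Z\wedge\Lambda,\Lambda)$ restricts to zero on $H$.

So $\Lambda\to B$ is an equivalence on restriction to $H$, and therefore after smashing with $E\mathcal F_+$. Consequently the square
$$\begin{array}{ccc}\Lambda&\longrightarrow&B\\ \downarrow&&\downarrow\\ \widetilde E\mathcal F\wedge\Lambda&\longrightarrow&\Theta\end{array}\tag{5.2}$$
is a homotopy pullback.

*Step 2: there is a pair $(L,j)$ with $\kappa_{L,j}(\Theta)\ne0$ and $P_G(L,j)\subseteq Q$.* Suppose not. There are only countably many conjugacy classes of subgroups of $G$. So we can choose compact objects $b_1,b_2,\ldots\notin Q$ such that every $\kappa_{L,j}$ that is nonzero on $\Theta$ vanishes on some $b_i$.

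Form the associative algebras $A_i=\bigwedge_{a\le i}(b_a\wedge Db_a)$. All $\kappa_{L,j}$ vanish on the ring $\operatorname{colim}_iA_i\wedge\Theta$, so it is zero by (S1). Since $\mathbb S$ is compact, the unit of some $A_i\wedge\Theta$ is null, and so $A_i\wedge\Theta=0$. Put $b=b_1\wedge\dots\wedge b_i$. Then $b\notin Q$. Also $b\wedge\Theta=0$, since $b$ is a retract of $b\wedge A_i$.

Smashing (5.2) with $b$ shows that
$$c=b\wedge\widetilde E\mathcal F\wedge\Lambda$$
is a retract of $b\wedge\Lambda$. It is thus a compact $\Lambda$-module. Write $c\vee\Sigma c\simeq x\wedge\Lambda$ with $x$ compact.

We have $\Phi^Hc=0$ and $\kappa_{H,m}(\Lambda)\ne0$, so $\kappa_{H,m}(x)=0$. Thus $x\in P$, and hence $c=0$. But $\kappa_{K,n}$ is nonzero on each of the three smash factors of $c$. This is a contradiction.

Fix such a pair $(L,j)$. Then $L\notin\mathcal F$ and $\kappa_{L,j}(B)\ne0$.

*Step 3: we may assume $L\le N$.* The spectrum $B$ is coinduced from the $N$-spectrum $B'=F(EW_+,\operatorname{res}_N\Lambda)$. The Wirthmüller isomorphism [LMS, II.6] gives
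$$B\simeq G_+\wedge_N(S^{-\tau}\wedge B'),$$
where $\tau$ is the tangent representation of $G/N$ at the identity coset.

A finite $L$-CW structure on $G/N$ gives a finite filtration of $\operatorname{res}_LB$. Each layer is a suspension of a spectrum induced from a subgroup $L\cap gNg^{-1}$, namely from the restriction of the $g$-conjugate of $S^{-\tau}\wedge B'$. The functor $\Phi^L$ kills spectra induced from proper subgroups of $L$. Since $\kappa_{L,j}$ is nonzero on some layer, we may replace $L$ by a conjugate so that
$$L\le N\quad\text{and}\quad\kappa_{L,j}(B')\neq0.\tag{5.3}$$

*Step 4: the inclusion for $L/H$.* As an $L$-space, $EW$ has all isotropy groups equal to $L\cap H$. So if $z$ is a compact $L$-spectrum with $\operatorname{res}_{L\cap H}(z\wedge\Lambda)=0$, then
$$z\wedge\operatorname{res}_LB'\simeq F(EW_+,z\wedge\operatorname{res}_L\Lambda)=0.$$
By (5.3), every such $z$ has $\kappa_{L,j}(z)=0$.

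If $L\cap H\ne H$, then (5.1) allows $z=\mathbb S$, which is absurd. Hence $H\le L\le N$. Also $L\neq H$, because $L\notin\mathcal F$.

Now let $z$ be the inflation to $L$ of an object of $P_{L/H}(1,m)$, with underlying spectrum $z_0$. The restriction of $z$ to $H$ is $z_0$ with trivial action. The spectrum $z_0$ with trivial $G$-action lies in $P$, so $\operatorname{res}_H(z\wedge\Lambda)=0$. Therefore $\kappa_{L,j}(z)=0$. This proves $P_{L/H}(1,m)\subseteq P_{L/H}(L/H,j)$.

*Step 5: $\Gamma=L/H$ is $p$-toral.* Let $T$ be a maximal torus of $\Gamma$, and let $S\le N_\Gamma(T)$ be the preimage of a Sylow $p$-subgroup of $N_\Gamma(T)/T$. Then $S$ is $p$-toral, and $\chi(\Gamma/S)=[N_\Gamma(T):S]$ is prime to $p$.

The equivariant Euler characteristic of $\Gamma/S$ is a self-map of the $\Gamma$-sphere whose degree on $\Phi^J$ is $\chi((\Gamma/S)^J)$ [LMS, V.1]. If $S\neq\Gamma$, its cofibre has contractible underlying spectrum, while its geometric $\Gamma$-fixed points are $\mathbb S\vee\Sigma\mathbb S$. This contradicts Step 4, so $S=\Gamma$. ∎

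**Corollary 5.2.** *Suppose $P_G(H,m)\subseteq P_G(K,n)$ with $m<\infty$. Then there are a chain $H=H_0\lhd\dots\lhd H_s$, with $H_s$ conjugate to $K$, and integers $m=m_0\ge\dots\ge m_s\ge n$, such that each $W_i=H_i/H_{i-1}$ is $p$-toral and*
$$m_{i-1}-m_i\ge r_{m_i}(\pi_0W_i,1).$$

*Proof.* Induct on $m+\dim G-\dim H$. If $H$ is conjugate to $K$, take $s=0$ and use (S4).

Otherwise take $(L,j)$ from Proposition 5.1. By (S4), $j\le m$. Inflating from $\pi_0(L/H)$ to $L/H$ gives $m-j\ge r_j(\pi_0(L/H),1)$.

If $\dim L=\dim H$, then $L/H$ is a nontrivial finite $p$-group, so it maps onto $C_p$. Inflation and [BS1] then give $m-j\ge r_j(C_p,1)=1$. So either $\dim L>\dim H$ or $j<m$. In both cases the inductive hypothesis applies to $P_G(L,j)\subseteq P_G(K,n)$. ∎

### Proof of Theorem C

Write $(*)$ for the condition that $G_0$ normalizes $H$ and $HG_0/H$ is a torus.

Suppose $r_n(G,H)<\infty$. Corollary 5.2 gives a subnormal chain from $H$ to $G$ with $p$-toral quotients. Refining it shows that $\ell(G,H)<\infty$.

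Next suppose $\ell(G,H)<\infty$, and choose a chain $(H_i)$ as in the definition of $\ell$. Let $\mathfrak h=\mathfrak h_0\subseteq\dots\subseteq\mathfrak h_s=\mathfrak g$ be the Lie algebras. Since $H\le H_{i-1}$, conjugation by $H$ is trivial on $H_i/H_{i-1}$, and hence on $\mathfrak h_i/\mathfrak h_{i-1}$. By complete reducibility, $H$ acts trivially on $\mathfrak g/\mathfrak h$. So $N_G(H)/H=(G/H)^H$ has the same dimension as $G/H$, and therefore $G_0\le N_G(H)$.

Each $\mathfrak h_i/\mathfrak h_{i-1}$ is abelian, so $\mathfrak g/\mathfrak h$ is solvable. The compact connected group $HG_0/H$ is thus a torus. So $(*)$ holds. We have shown that both numbers are infinite when $(*)$ fails.

Now assume $(*)$. A chain from $H$ to $G$ projects to a chain from $\bar H$ to $\pi_0G$ in which the circle steps become trivial. Conversely, a chain from $\bar H$ to $\pi_0G$ lifts to a chain from $HG_0$ to $G$, which we can precede by circle steps from $H$ to $HG_0$. So $\ell(G,H)=\ell(\pi_0G,\bar H)$.

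Inflation gives $r_n(G,H)\ge r_n(\pi_0G,\bar H)$. For the reverse inequality, suppose $r=r_n(\pi_0G,\bar H)$ is finite. Let $X$ be a finite based $G$-CW complex with $X^H$ $K(n+r)$-acyclic. Since $\ell(HG_0,H)=0$, Theorem A shows that $X^{HG_0}=(X^{G_0})^{\bar H}$ is $K(n+r)$-acyclic. As $X^{G_0}$ is a finite $\pi_0G$-complex, $X^G$ is $K(n)$-acyclic. ∎

### Proof of Theorem D

**Part 1.** The condition is sufficient by (S3) and Theorem A applied to $H'\le K$.

For necessity, take the chain of Corollary 5.2. By (F),
$$\ell(H_s,H)\le\sum_i\ell(\pi_0W_i,1)=\sum_ir_{m_i}(\pi_0W_i,1)\le m-n.$$
Now conjugate $H_s$ to $K$.

**Part 2.** By [BGH, Theorem 1.3], a conjugation-invariant function $f$ is a type function if and only if it is locally constant and *admissible*. In our indexing, admissibility means that
$$P_G(H,f(H)-1)\not\subseteq P_G(K,f(K))\quad\text{whenever }f(H)\ge1\text{ and }f(K)<\infty,$$
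where $\infty-1=\infty$.

Type functions satisfy the two stated inequalities by part 1. Conversely, let $f$ be locally constant and satisfy these inequalities. Iterating them gives
$$f(H)\le f(K)+\ell(K,H)\qquad(H\le K).\tag{5.4}$$
Suppose $f$ is not admissible, so that $P_G(H,f(H)-1)\subseteq Q=P_G(K,f(K))$ with $f(K)<\infty$.

If $f(H)<\infty$, part 1 gives $f(H)-1\ge f(K)+\ell(K,H')$ for some conjugate $H'\le K$ of $H$. This contradicts (5.4).

If $f(H)=\infty$, consider the set
$$\Omega=\{J\le G:\ f(J)=\infty\ \text{ and }\ P_G(J,\infty)\subseteq Q\},$$
which contains $H$. A totally ordered family in $\Omega$ converges in the Hausdorff metric to the closure of its union. This closure lies in $\Omega$, because $f$ and the type function of each compact object are locally constant. By Zorn's lemma, $\Omega$ has a maximal element $J$.

Since $f(K)<\infty$, the subgroup $J$ is not conjugate to $K$. Proposition 5.1 gives $J\lhd L$, with $L/J$ nontrivial and $p$-toral, such that
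$$P_G(L,\infty)\subseteq P_G(L,j)\subseteq Q$$
for some $j$. As $\ell(L,J)<\infty$, inequality (5.4) forces $f(L)=\infty$. So $L\in\Omega$, contradicting the maximality of $J$.

Hence $f$ is admissible. ∎
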